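\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Roman{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\AR}{\mathcal{A}}
\newcommand{\BR}{\mathcal{B}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\Bbbk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Defn}[1]{\textbf{#1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}

\title{Combinatorial Lefschetz theorems beyond manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a triangulated space with a fundamental class, and a generic Artinian reduction of its real face ring. How singular may the space be before the hard Lefschetz theorem breaks down? Which polynomials can serve as the Lefschetz operator?

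The theorem is known for orientable mod $2$ homology manifolds, and is known to fail for a rational homology sphere. We show that no restriction on the space is needed. In characteristic zero, hard Lefschetz and the Hall--Laman relations below the middle degree hold for every simplicial cycle, with arbitrary singularities, whose triangulation is full in the sense of PL topology. For all other triangulations, the defect is at most the number of faces of the relevant dimension that violate fullness. In addition:
\begin{enumerate}
\item The operator may be any form of the right degree that vanishes at no vertex. On orientable manifolds we characterize all Lefschetz operators, and prove that their Hodge--Riemann forms are anisotropic below the middle degree, whatever the torsion in homology.
\item McMullen's $g$-conjecture holds for every rational homology sphere that is fully triangulated or has isolated singularities.
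\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The approach via genericity}
The main theorem of Adiprasito \cite{Adi18} concerns a PL $(d-1)$-sphere and a generic Artinian reduction $\AR$ of its real face ring. For a generic linear form $\ell$, it asserts that $\ell^{d-2k}\colon\AR^k\to\AR^{d-k}$ is an isomorphism. It also asserts the \emph{Hall--Laman relations}: the form $\deg(\ell^{d-2k}uu')$ stays nondegenerate on squarefree monomial ideals and on their annihilators.

Papadakis and Petrotou \cite{PP} discovered that in characteristic two the generic pairing is even anisotropic, and Adiprasito, Papadakis and Petrotou \cite{APP} extended this to pseudomanifolds and cycles. Karu and Xiao \cite{KX} lifted anisotropy to the rationals for mod $2$ homology spheres and $\ell=\sum x_v$; see \cite{LNS} for manifolds without $2$-torsion. In characteristic zero, hard Lefschetz is now known for all orientable mod $2$ homology manifolds, see \cite[Appendix D]{AH}.

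Singular spaces behave differently. Adiprasito and Hakavuori \cite[Appendix B]{AH} recently constructed a rational homology $6$-sphere without the Lefschetz property in characteristic zero. So the statements for rational spheres and for cycles in \cite[Section 9]{Adi18} and \cite[Theorem I]{APP} need a further hypothesis in that characteristic. We supply one that places no condition on the space at all.

\subsection{Beyond manifolds}
Throughout, $\kk$ is a field of characteristic zero, $\mu\ne0$ is a simplicial $(d-1)$-cycle with coefficients in $\kk$, and $M$ is its support. We work with the generic Artinian reduction
\[
\AR(M)=K[M]/(\theta_1,\dots,\theta_d),\qquad \theta_i=\sum_v a_{iv}x_v,\qquad K=\kk(a_{iv}),
\]
where the $a_{iv}$ are indeterminates. The cycle defines a map $\deg\colon\AR^d(M)\to K$. We write $\BR=\BR(\mu)$ for the Poincar\'e duality algebra obtained by dividing $\AR(M)$ by the kernel of the pairing $\deg(uu')$. For a rational homology sphere, $\BR=\AR(M)$.

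Call a face \Defn{regular} if its link is a mod $2$ homology sphere, and \Defn{singular} otherwise. The \Defn{level} $\delta(\sigma)$ of a nonempty face is $d-1$ if $\sigma$ is regular. Otherwise it is the dimension of the intrinsic PL stratum containing the interior of $\sigma$, see Section~\ref{ssc:strata}. A face \Defn{floats} if each of its vertices has smaller level than the face itself, and $M$ is \Defn{full} if no face floats.

Equivalently, the subcomplexes $\{\delta\le m\}$ are induced, which is the usual meaning of fullness \cite{RS}. Every triangulation of a mod $2$ homology manifold is full. Every $M$ becomes full after one barycentric subdivision, and stays full under arbitrary further subdivision.

\begin{mthm}\label{mthm:main}
Let $k<d/2$, and let $f\in\kk[M]$ be a form of degree $d-2k$ in which $x_v^{d-2k}$ occurs for every regular vertex $v$, for instance $f=(\sum x_v)^{d-2k}$. If $M$ is full, then we have:
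\begin{enumerate}
\item \emph{Hard Lefschetz property:} Multiplication by $f$ is an isomorphism $\BR^k\to\BR^{d-k}$.
\item \emph{Hall--Laman relations:} The form $Q_f(u,u')=\deg(fuu')$ is nondegenerate on the degree $k$ part of every monomial ideal of $\BR$, and of the annihilator of every monomial ideal.
\end{enumerate}
For arbitrary $M$, the kernel in \textup{(1)} and each of the radicals in \textup{(2)} has dimension at most the number of floating faces with $d-k$ vertices.
\end{mthm}

For a given $f$, these are statements about the ranks of finitely many matrices of rational functions. They therefore persist when $(a_{iv})$ is specialized to any point of a nonempty Zariski open set. For $\kk=\R$ we obtain an open dense set of real Artinian reductions, as in \cite{Adi18}.

\subsection{Arbitrary operators}
The main auxiliary result says that, away from the singularities, the coefficients of an operator do not matter. For $f\in\kk[M]$, let $\II_f\subset\BR$ be the ideal generated by the squarefree monomials $x_{\supp\alpha}$, where $x^\alpha$ runs over the monomials of $f$. Plainly $f\BR\subset\II_f$. As in Hall's marriage theorem, the evident obstruction is the only one.

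\begin{mthm}\label{mthm:hall}
Let $k\le d/2$, and let $f\in\kk[M]$ be a form of degree $d-2k$ all of whose monomials have regular support. Then for $u\in\BR^k$,
\[
\deg(fu^2)=0\quad\Longleftrightarrow\quad fu=0\quad\Longleftrightarrow\quad \II_f\,u=0 .
\]
Consequently $f\BR^k=\II_f^{d-k}$. Thus $f\colon\BR^k\to\BR^{d-k}$ is an isomorphism if and only if $\II_f^{d-k}=\BR^{d-k}$, and in that case $Q_f$ is nondegenerate on every subspace of $\BR^k$.
\end{mthm}

The hypothesis on $f$ is vacuous if $M$ is a mod $2$ homology sphere, so Theorem~\ref{mthm:hall} contains the main theorem of \cite{Adi18}. It is also vacuous if $M$ is a mod $2$ homology manifold and $k<d/2$. The Hall--Laman relations for manifolds were left open in \cite[Section 9]{Adi18}.

\subsection{Why fullness? Limits of the theorems}
By the example of \cite{AH}, fullness cannot be omitted from Theorem~\ref{mthm:main}(1). The range $k<d/2$ cannot be enlarged either. For $k=d/2$, part (1) is trivial, and part (2) fails on $\R\mathrm{P}^3$, see Example~\ref{ex:rp3}.

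Lefschetz properties of barycentric subdivisions of shellable and Cohen--Macaulay complexes were studied in \cite{KN,MY}, using the special combinatorics of that subdivision. Full complexes have no such structure, since they include all triangulated spheres.

\subsection{Key ideas}
\begin{enumerate}
\item We compute the $2$-adic absolute value of $\deg(fu^2)$ exactly. We only ask that $u$ be integral on stars of regular faces, so global torsion and singularities never enter. Cancellation between monomials of $f$ is excluded by contracting its Newton polytope to a point, in the manner of a Frobenius splitting.
\item Rescaling the ray of a vertex localizes the radical of $Q_f$ at that vertex. This is an infinitesimal version of the perturbation lemma in \cite[Section 6]{Adi18}. It shows that the radical is invisible from regular vertices.
\item What remains lives on the singular locus. There at least one of the $\theta_i$ is superfluous as a parameter, and it acts as a Lefschetz element on links inside a stratum. The use of Lefschetz elements of links to get global surjectivity goes back to Swartz \cite{Swartz}.
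\end{enumerate}

\subsection{Applications}
In Theorem~\ref{mthm:main} one may take $f=\ell_1\cdots\ell_{d-2k}$ for any linear forms over $\kk$ with nonzero coefficients. This is a mixed Lefschetz theorem with no positivity or mutual genericity of the factors. On an orientable manifold, Theorem~\ref{mthm:hall} also applies to the Chern classes, that is, the elementary symmetric polynomials in the $x_v$. They are Lefschetz operators because squarefree monomials span $\BR$. For face numbers, we obtain the following.

\begin{mcor}\label{mcor:g}
\leavevmode
\begin{enumerate}
\item Let $\varSigma$ be a rational homology $(d-1)$-sphere in which every face with at least $d/2+1$ vertices contains an edge of the same level. Then $\varSigma$ has the $f$-vector of a simplicial $d$-polytope. This applies if $\varSigma$ is full, and also if its only nonempty singular faces are vertices.
\item Let $\varDelta$ be a full $(d-1)$-complex that is doubly Cohen--Macaulay over $\Q$. Then $h_k\le h_{d-k}$ for $k\le d/2$, and the $g$-vector of $\varDelta$ is an $M$-vector.
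\end{enumerate}
\end{mcor}

\subsection{Future directions}
We do not decide the numerical $g$-conjecture for all rational homology spheres. Corollary~\ref{cor:local} identifies the Lefschetz defect of such a sphere with that of the subcomplex induced on its singular vertices. We do not know whether this defect can ever force a violation of McMullen's inequalities.

\section{Design of the paper}
Section~\ref{sec:basics} recalls the degree map and the stratification. Section~\ref{sec:two} proves the one identity that we need in characteristic two. Section~\ref{sec:norm} lifts it to characteristic zero and proves Theorem~\ref{mthm:hall}. Theorem~\ref{mthm:main} follows in Section~\ref{sec:descent}, and Corollary~\ref{mcor:g} in Section~\ref{sec:faces}. No earlier Lefschetz theorem is used in the proofs.

\section{Basic notions}\label{sec:basics}

\subsection{Face rings}
We write $x_\sigma=\prod_{v\in\sigma}x_v$, and $|\alpha|$ for the degree of $x^\alpha$. Inequalities, minima and rounding of exponent vectors are taken coordinatewise. The monomials of an element of a face ring are those that have a nonzero coefficient and are supported on a face. Let $\Theta=(\theta_1,\dots,\theta_d)$, and let $a_v$ be the column $(a_{iv})_i$. We order each facet $F$, and write $\mu_F$ for its coefficient in $\mu$ and $[F]=\det(a_v)_{v\in F}$.

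An $(n-1)$-complex $S$ is a \Defn{homology sphere} over a field if the link of each face $\sigma$, including $\sigma=\emptyset$, has the homology of an $(n-1-|\sigma|)$-sphere. A mod $2$ homology sphere is also a rational one, by universal coefficients. We use the following standard fact \cite[Chapter II]{Stanley96}.
\begin{itemize}
\item[(G)] Let $S$ be a homology $(n-1)$-sphere over a field, and let $\rho$ be a possibly empty simplex. Then every Artinian reduction of the face ring of the join $\rho*S$ over that field is a Poincar\'e duality algebra of socle degree $n$, with Hilbert function $h(S)$.
\end{itemize}

\begin{lem}[\cite{Lee}]\label{lem:span}
In $\AR(M)$, a monomial of degree $j$ with support $\tau$ is a linear combination of the $x_\sigma$ with $\sigma\supseteq\tau$ and $|\sigma|=j$.
\end{lem}

\begin{proof}
If $x_v^2$ divides the monomial, use the parameters to write one factor $x_v$ as a combination of variables outside $\tau$. This enlarges the support, and we repeat.
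\end{proof}

\subsection{The degree map}
We need a relative form of Brion's formula \cite{Brion}, see also \cite[Section 2]{KX}. Let $L$ be the field of rational functions in the $a_{iv}$ over any field, and let $y=(y_1,\dots,y_d)$ be new variables. For a facet $F$, let $x^F$ be the solution of $\Theta(x)=y$ supported on $F$. Its entries $x^F_v$, $v\in F$, are a basis of the linear forms in $y$. For a $(d-1)$-chain $\nu$ on $M$ and $g\in L[M]$, put
\begin{equation}\label{eq:brion}
\int_\nu g\ =\ \sum_F\frac{\nu_F\,g(x^F)}{[F]\prod_{v\in F}x^F_v}\ \in\ L(y).
\end{equation}
Let $\Omega$ be a set of faces that is closed under passing to larger faces. Let $I_\Omega\subset L[M]$ be the ideal spanned by the monomials with support in $\Omega$.

\begin{lem}\label{lem:poly}
If $\partial\nu$ vanishes on all ridges in $\Omega$, then $\int_\nu g\in L[y]$ for all $g\in I_\Omega$.
\end{lem}

\begin{proof}
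If $F=R\cup\{v\}$, then $[F]x^F_v=\pm\det(a_R,y)$. So the only possible poles are simple poles along the hyperplanes spanned by ridges $R$. On such a hyperplane, all $x^F$ with $F\supset R$ restrict to the same point $x^R$, which is supported on $R$. The residues of these facets add up to
\[
\pm(\partial\nu)_R\,\frac{g(x^R)}{\prod_{w\in R}x^R_w}.
\]
If $R\in\Omega$, then $(\partial\nu)_R=0$. If $R\notin\Omega$, then $g(x^R)=0$.
\end{proof}

The integral lowers degrees by $d$ and satisfies $\int_\nu\theta_ig=y_i\int_\nu g$. In degree $d$, it therefore gives a map $\deg_\nu\colon I_\Omega^d\to L$ that kills $\Theta I_\Omega^{d-1}$ and sends $x_F$ to $\nu_F/[F]$. For $\nu=\mu$ and $\Omega=M$, this is the map $\deg$ of the introduction.

\subsection{Strata and full triangulations}\label{ssc:strata}
The \Defn{intrinsic dimension} of a point $p\in|M|$ is the largest $m$ such that the germ of $|M|$ at $p$ is PL homeomorphic to the germ of $\R^m\times cP$ at $(0,\text{apex})$. Here $cP$ is the cone over a compact, possibly empty, polyhedron; see \cite{Akin}. This number is constant on the interior of a face. It is the level of that face if the face is singular.

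A nonempty face is regular exactly if $|M|$ is a mod $2$ homology manifold near its interior points. Hence the level is a function on $|M|$ that depends only on the PL germ, and singular faces have level at most $d-2$. Let $M_m$ consist of the empty face and the faces of level at most $m$.

\begin{lem}\label{lem:strata}
If $\emptyset\ne\rho\subset\sigma$, then $\delta(\rho)\le\delta(\sigma)$, so $M_m$ is a subcomplex. If $\delta(\rho)=m\le d-2$, then the link of $\rho$ in $M_m$ is a mod $2$ homology sphere of dimension $m-|\rho|$.
\end{lem}

\begin{proof}
A face that contains a regular face is regular. So let $\rho$ be singular of level $m$, and take a chart $\R^m\times cP$ at an interior point of $\rho$. The points of the axis $\R^m\times\{\text{apex}\}$ all have the same germ, and so have level $m$. Off the axis, the chart is $\R^{m+1}\times P$, and the level exceeds $m$.

Every face containing $\rho$ has interior points in the chart. This gives the first claim. Moreover $|M_m|$ meets the chart in the axis, which is an $m$-manifold. Computing local homology at these points gives the second claim.
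\end{proof}

Thus $M$ is full if and only if every $M_m$ is an induced subcomplex. Every subcomplex becomes induced after barycentric subdivision. An induced subcomplex meets each simplex in a face, hence in a convex set, and so it stays induced under subdivision. This justifies the assertions on fullness in the introduction.

\section{The Parseval--Rayleigh identity on the regular part}\label{sec:two}

From now on, $\Omega$ is the set of regular faces. In this section we work over $\kappa=\kappa_0(a_{iv})$, where $\kappa_0$ has characteristic two, and $\nu$ is the sum of all facets. A regular ridge lies in exactly two facets, so Lemma~\ref{lem:poly} provides a degree map $\overline{\deg}$ on $I_\Omega\subset\kappa[M]$.

Let $\sqrt{x^\beta}$ denote $x^{\beta/2}$ if all entries of $\beta$ are even, and $0$ otherwise. For a sequence of vertices $\mathbf v=(v_1,\dots,v_d)$, put $a_{\mathbf v}=\prod_i a_{iv_i}$ and $x_{\mathbf v}=\prod_i x_{v_i}$.

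The following identity is known in the absolute case. Its differential form was conjectured in \cite{PP} and proved in \cite[Theorem 4.1]{KX}; see also \cite{KLS,AKOPP}. We include a proof because we need it on $I_\Omega$.

\begin{lem}\label{lem:pr}
For every monomial $x^\alpha\in I_\Omega$ of degree $d$,
\[
\overline{\deg}\,x^\alpha=\sum_{\mathbf v}a_{\mathbf v}\Big(\overline{\deg}\sqrt{x^\alpha x_{\mathbf v}}\Big)^2 .
\]
\end{lem}

\begin{proof}
Let $D=\partial_{y_1}\cdots\partial_{y_d}$. Fix a facet $F$, and use $x_v=x_v^F$, $v\in F$, as coordinates on $y$-space. Then $\partial_{x_v}=\sum_ia_{iv}\partial_{y_i}$. In characteristic two we have $\partial_{y_i}^2=0$, so $\prod_{v\in F}\partial_{x_v}=[F]D$. For $\beta$ supported in $F$, it follows that
\[
D\,\frac{x^\beta}{[F]x_F}=\prod_{v\in F}(\beta_v-1)\cdot\frac{x^\beta}{[F]^2x_F^2}=\Big(\frac{\sqrt{x^\beta}}{[F]x_F}\Big)^2 .
\]
Summing over $F$ gives $D\int_\nu x^\beta=(\int_\nu\sqrt{x^\beta})^2$ for all $\beta$. Now apply $D$ to
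\[
y_1\cdots y_d\,\overline{\deg}\,x^\alpha=\int_\nu\theta_1\cdots\theta_d\,x^\alpha=\sum_{\mathbf v}a_{\mathbf v}\int_\nu x^\alpha x_{\mathbf v}.\qedhere
\]
\end{proof}

Call a form $g\in I_\Omega$ \Defn{null} if $\overline{\deg}(gq)=0$ for all monomials $q$ of complementary degree.

\begin{cor}\label{cor:null}
Let $w_\epsilon\in\kappa[M]$ be forms of degree $(d-|\epsilon|)/2$, indexed by distinct sets of vertices $\epsilon$, such that $x_\epsilon w_\epsilon\in I_\Omega$. If $\overline{\deg}\sum_\epsilon x_\epsilon w_\epsilon^2=0$, then every $x_\epsilon w_\epsilon$ is null.
\end{cor}

\begin{proof}
Squaring is additive, so Lemma~\ref{lem:pr} gives
\[
0=\sum_{\mathbf v}a_{\mathbf v}\Big(\sum_\epsilon\overline{\deg}\big(w_\epsilon\sqrt{x_\epsilon x_{\mathbf v}}\big)\Big)^2 .
\]
The $a_{\mathbf v}$ are distinct squarefree monomials, hence linearly independent over the subfield of squares of $\kappa$. So each inner sum vanishes. Given $\epsilon$ and a monomial $q$ of degree $(d-|\epsilon|)/2$, choose $\mathbf v$ with $x_{\mathbf v}=x_\epsilon q^2$. The inner sum is then $\overline{\deg}(x_\epsilon w_\epsilon q)$.
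\end{proof}

This settles the case in which the operator is a monomial.

\begin{lem}\label{lem:mono}
Let $|\alpha|=d-2k$, let $\rho=\supp\alpha$ be regular, and let $u\in\kappa[M]$ have degree $k$. If $x_\rho u$ is not null, then $\overline{\deg}(x^\alpha u^2)\ne0$.
\end{lem}

\begin{proof}
Among the $\beta\le\alpha$ with support $\rho$ for which $x^\beta u$ is not null, take a maximal one. Choose $\eta\ge\beta$ with $|\eta|=d-k$ and $\overline{\deg}(x^\eta u)\neq0$. Put $\beta'=\min(2\beta,\alpha)$. Since $\beta'\le2\eta$ and $|\beta'|\le d-2k\le|2\eta|$, there is a $\gamma$ with
\[
\beta'\le\gamma\le2\eta,\qquad|\gamma|=d-2k .
\]
Its support is a face containing $\rho$, and so is regular. As $\lceil\gamma/2\rceil\le\eta$, the form $x^{\lceil\gamma/2\rceil}u$ is not null.

Apply Corollary~\ref{cor:null} with a single term, where $\epsilon$ is the set of odd entries of $\gamma$ and $w_\epsilon=x^{\lfloor\gamma/2\rfloor}u$. It gives $\overline{\deg}(x^\gamma u^2)\ne0$. In particular $x^{\beta'}u$ is not null, so $\beta'=\beta$ by maximality. Since $\beta$ is positive on $\rho$, this forces $\beta=\alpha$, and then $\gamma=\alpha$.
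\end{proof}

\section{Hodge--Riemann relations at the prime two}\label{sec:norm}

We return to characteristic zero. Theorem~\ref{mthm:hall} may be checked after extending $\kk$, so in its proof we assume that $\kk$ is algebraically closed.

\subsection{Normalizing the cycle}
Fix representatives for $\kk^\times/\{\pm1\}$, and write $\mu_F=\lambda_F\nu_F$ with $\lambda_F$ a representative and $\nu_F=\pm1$. The two facets at a regular ridge have the same $\lambda_F$, because $\partial\mu=0$. Hence $\partial\nu$ vanishes on regular ridges, and $\deg_\nu$ is defined on $I_\Omega$.

The facets containing a regular face $\rho$ are connected through regular ridges, so they share a value $\lambda_\rho\ne0$. By \eqref{eq:brion},
\begin{equation}\label{eq:scale}
\deg(x_\rho g)=\lambda_\rho\deg_\nu(x_\rho g).
\end{equation}

\subsection{Local integrality}
Extend the $2$-adic absolute value from $\Q$ to $\kk$. Extend it further to $K$ by the Gauss norm, so that the absolute value of a polynomial in the $a_{iv}$ is the largest absolute value of a coefficient. Then $|K^\times|=|\kk^\times|$. The valuation ring $\OO\subset K$ has residue field $\kappa=\kappa_0(a_{iv})$, with $\kappa_0$ of characteristic two.

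The denominators in \eqref{eq:brion} have Gauss norm one in $K(y)$. Therefore $\deg_\nu$ maps forms with coefficients in $\OO$ to $\OO$, and it reduces to $\overline{\deg}$. For a form $g\in I_\Omega\subset K[M]$ of degree at most $d$, define
\[
\|g\|=\max\big\{|\deg_\nu(gq)|:\ q\text{ a monomial of complementary degree}\big\}.
\]
Write $g\sim g'$ if $\|g-g'\|=0$. This relation is preserved by multiplication with forms. By \eqref{eq:scale}, for regular $\rho$ we have $\|x_\rho u\|=0$ if and only if $x_\rho u=0$ in $\BR$.

\begin{lem}\label{lem:int}
Let $\rho$ be regular, and let $u\in K[M]$ have degree $k\le d-|\rho|$. If $\|x_\rho u\|\le1$, then $x_\rho u\sim x_\rho u'$ for some $u'\in\OO[M]$ of degree $k$.
\end{lem}

\begin{proof}
Apply (G) to the star $\rho*\lk\rho$, both over $K$ and over $\kappa$. The two Artinian reductions have the same dimension $h$ in degree $k$. Their perfect pairings are $\deg_\nu(x_\rho gg')$ and $\overline{\deg}(x_\rho gg')$, since these degree maps are nonzero on facets.

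Choose $h$ monomials $b_i$ of degree $k$ and $h$ monomials $b'_j$ of degree $d-|\rho|-k$ whose pairing matrix is invertible over $\kappa$. Then the matrix $(\deg_\nu(x_\rho b_ib'_j))$ is invertible over $\OO$. Hence the $b_i$ are a basis in degree $k$ over $K$. The pairings of $u$ with the $b'_j$ lie in $\OO$, so the coordinates of $u$ in this basis lie in $\OO$ as well.
\end{proof}

\subsection{Contracting the Newton polytope}
The next identity says that the monomials of $f$ never cancel against each other. It plays the role that positivity plays in the classical Hodge--Riemann relations.

\begin{thm}\label{thm:norm}
Let $f=\sum f_\alpha x^\alpha\in\kk[M]$ be a nonzero form of degree $d-2k$ whose monomials have regular support. For every $u\in K[M]$ of degree $k$,
\[
|\deg_\nu(fu^2)|\ =\ \max_\alpha\ |f_\alpha|\,\|x_{\supp\alpha}\,u\|^2 .
\]
\end{thm}

\begin{proof}
Fix $u$, and denote the right side by $N(f)$. If $N(f)=0$, both sides vanish. Otherwise we scale $f$ by an element of $\kk$ so that $N(f)=1$. Write $f_\beta=c_\beta^2$ with $c_\beta\in\kk$. Lemma~\ref{lem:int} gives $u_\beta\in\OO[M]$ with
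\begin{equation}\label{eq:lift}
x_{\supp\beta}\,c_\beta u\ \sim\ x_{\supp\beta}\,u_\beta .
\end{equation}
Hence $\deg_\nu(fu^2)=\sum_\beta\deg_\nu(x^\beta u_\beta^2)\in\OO$. This proves the inequality $\le$.

Suppose that the inequality is strict for some $f$. Choose such an $f$ whose set of exponents has the smallest $\ell^1$-diameter, and normalize it as above. Denoting residues by a bar, we have
\begin{equation}\label{eq:res}
\overline{\deg}\sum_\beta x^\beta\bar u_\beta^2=0 .
\end{equation}
Fix an $\alpha$ at which the maximum $N(f)=1$ is attained, so that $x_{\supp\alpha}\bar u_\alpha$ is not null. By Lemma~\ref{lem:mono}, $f$ has more than one monomial. So the diameter is positive.

Group the terms of \eqref{eq:res} according to the set $\epsilon$ of odd entries of $\beta$. The sum becomes $\sum_\epsilon x_\epsilon w_\epsilon^2$, where $w_\epsilon$ is the sum of the $x^{\lfloor\beta/2\rfloor}\bar u_\beta$ in the group. By Corollary~\ref{cor:null}, the form $\sum_{\beta\equiv\alpha}x^{\lceil\beta/2\rceil}\bar u_\beta$ is null, where the congruence is modulo $2$. Since $\lceil\beta/2\rceil$ has the same support as $\beta$, we conclude from \eqref{eq:lift} that
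\[
\|gu\|<1\qquad\text{for}\qquad g=\sum_{\beta\equiv\alpha}c_\beta x^{\lceil\beta/2\rceil}.
\]
Now consider the form
\[
f'=c_\alpha x^{\lfloor\alpha/2\rfloor}g=\sum_{\beta\equiv\alpha}c_\alpha c_\beta\,x^{(\alpha+\beta)/2}\ \in\ \kk[M]
\]
of degree $d-2k$. Each of its monomials is divisible by $x_{\supp\alpha}$, and so has regular support. For the same reason, \eqref{eq:lift} lets us replace one factor $c_\alpha u$ by $u_\alpha$:
\[
|\deg_\nu(f'u^2)|=\big|\deg_\nu\big(gu\cdot x^{\lfloor\alpha/2\rfloor}u_\alpha\big)\big|\le\|gu\|<1 .
\]
The coefficient of $x^\alpha$ in $f'$ is $f_\alpha$, so $N(f')\ge1$. Thus the inequality is strict for $f'$ too. But the exponents of $f'$ have at most half the diameter of those of $f$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{mthm:hall}}]
The implications from right to left are clear. Suppose that $\deg(fu^2)=0$, where $f\ne0$. By \eqref{eq:scale}, we have $\deg_\nu(\tilde fu^2)=0$ for $\tilde f=\sum\lambda_{\supp\alpha}f_\alpha x^\alpha$, and $\tilde f$ has the same monomials as $f$. Theorem~\ref{thm:norm} gives $\II_fu=0$.

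So the kernel of $f$ on $\BR^k$ is the orthogonal complement of $\II_f^{d-k}$. By Poincar\'e duality it is also the orthogonal complement of $f\BR^k$, whence $f\BR^k=\II_f^{d-k}$. If the kernel is zero, then $Q_f$ is anisotropic, and so it is nondegenerate on every subspace.
\end{proof}

\begin{rem}
On an orientable mod $2$ homology manifold, this determines the rank of every form $f\in\kk[M]$ of degree $r\ge1$ in every degree. Let $2k+r\le d$, and let $u\in\BR^k$ satisfy $fu=0$. For a monomial $x^\alpha$ of $f$ and $v\in\supp\alpha$, Theorem~\ref{mthm:hall} applied to $fx_v^{d-2k-r}$ gives $x_{\supp\alpha}u=0$. So the kernel is again the annihilator of $\II_f$. The maps in the remaining degrees are dual to these.
\end{rem}

\subsection{Avocation: The middle degree}
The effect of the torsion of $\R\mathrm{P}^3$ on the middle form was pointed out in \cite{AH}. Here is a direct argument for the statement that we need.

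\begin{ex}\label{ex:rp3}
Let $M$ be the antipodal quotient of the barycentrically subdivided boundary of the $4$-dimensional crosspolytope. Let $H$ be a coordinate hemisphere, $\pi\colon H\to M$ the projection, and $N=\pi(\partial H)\cong\R\mathrm{P}^2$. The pullback $\pi^*x_v=\sum_{\pi w=v}x_w$ identifies the ideal $I\subset K[M]$ of monomials supported outside $N$ with the ideal of interior monomials of $H$. It preserves degree maps, where $H$ carries the parameters $\pi^*\Theta$.

The complex $N$ is Cohen--Macaulay over $K$, with $h_2-h_1=3$. So there is a nonzero functional $\omega$ on the degree two part of $K[N]/(\theta_1,\dots,\theta_4)$. Define $\tilde\omega$ on the quadratic monomials of $H$ by $\tilde\omega(x_wx_{w'})=\frac12\omega(x_{\pi w}x_{\pi w'})$ on $\partial H$, and by zero in the interior. As $\partial H\to N$ is a double cover, $\tilde\omega$ kills the parameters, and $\tilde\omega(\pi^*g)=\omega(g|_N)$.

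The interior ideal of the ball $H$ is its canonical module \cite[Section II.7]{Stanley96}. Hence $\tilde\omega$ is the pairing with $\pi^*u$ for some $u\in I$ of degree two, and $\deg(ug)=\omega(g|_N)$ for all $g$. Thus $u$ is nonzero in $\BR^2$, lies in $I$, and is orthogonal to $I$.
\end{ex}

\section{Descent along the strata and proof of the main theorem}\label{sec:descent}

\subsection{Localizing the radical}
For $f\in\kk[M]$ and a vertex $v$, put $f_{[v]}=x_v\,\partial f/\partial x_v$. As the characteristic is zero, its monomials are exactly those of $f$ that are divisible by $x_v$.

\begin{lem}\label{lem:euler}
Let $U\subset\BR^k$ be the degree $k$ part of a monomial ideal or of its annihilator, and let $f\in\kk[M]$ have degree $d-2k$. If $u$ lies in the radical of $Q_f|_U$, then $\deg(f_{[v]}u^2)=0$ for every vertex $v$.
\end{lem}

\begin{proof}
Consider the $\kk$-linear derivation
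\[
D_v=\sum_ia_{iv}\frac{\partial}{\partial a_{iv}}-x_v\frac{\partial}{\partial x_v}
\]
of $K[M]$. It kills each $\theta_i$, and so acts on $\AR(M)$. Both $x_F$ and $\mu_F/[F]$ are eigenvectors of $D_v$, with eigenvalue $-1$ if $v\in F$ and $0$ otherwise. The $x_F$ span $\AR^d(M)$, so $D_v$ commutes with $\deg$. By the Leibniz rule, it descends to $\BR$.

Every monomial is an eigenvector of $D_v$. Hence $D_v$ preserves monomial ideals and, again by the Leibniz rule, their annihilators. So $D_vu\in U$. Differentiating $\deg(fu^2)=0$ gives
\[
0=-\deg(f_{[v]}u^2)+2\,Q_f(u,D_vu)=-\deg(f_{[v]}u^2).\qedhere
\]
\end{proof}

\subsection{A spare parameter}

\begin{lem}\label{lem:spare}
Let $\varGamma=\rho*S$ be a subcomplex of $M$, where $\rho$ is a simplex and $S$ is a mod $2$ homology $(n-1)$-sphere. If $|\rho|+n<d$, then $K[\varGamma]/(\Theta)$ vanishes in all degrees $j>n/2$.
\end{lem}

\begin{proof}
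Vanishing in degree $j$ is a Zariski open condition on $\Theta$. So it suffices to find one choice of $d$ linear forms, over some extension of $\kk$, for which it holds. Take the $x_v$ with $v\in\rho$, then $n$ generic forms on $S$, then $\ell=\sum_{w\in S}x_w$, and fill up with zeros. The quotient is $\AR(S)/(\ell)$, which vanishes for $j>n$. For $n/2<j\le n$, Theorem~\ref{mthm:hall} applied to $S$ shows that $\ell^{2j-n}\AR^{n-j}(S)=\AR^j(S)$.
\end{proof}

\subsection{The descent}
For the applications we allow one more parameter. A face $\sigma$ with at least $t$ vertices is \Defn{$t$-floating} if all its subfaces with $t$ vertices have smaller level than $\sigma$. Thus $1$-floating means floating.

\begin{prp}\label{prp:descent}
Let $1\le t\le d-2k$ and $u\in\BR^k$. Assume that
\begin{enumerate}
\item $x_\rho u=0$ for every regular face $\rho$ with $t$ vertices, and
\item $\deg(x_\sigma u)=0$ for every $t$-floating face $\sigma$ with $d-k$ vertices.
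\end{enumerate}
Then $u=0$.
\end{prp}

\begin{proof}
Suppose that $u\ne0$. By Poincar\'e duality and Lemma~\ref{lem:span}, there is a face $\sigma$ with $d-k$ vertices and $\deg(x_\sigma u)\ne0$. Choose it so that $m=\delta(\sigma)$ is maximal. By Lemma~\ref{lem:span} and the monotonicity of $\delta$, the element $u$ pairs to zero with every monomial whose support is not in $M_m$.

By (2), there is a $\rho\subset\sigma$ with $t$ vertices and $\delta(\rho)=m$. Since $x_\rho u\ne0$, it is singular by (1), so $m\le d-2$. By Lemma~\ref{lem:strata}, the star of $\rho$ in $M_m$ is $\varGamma=\rho*S$, where $S$ is a mod $2$ homology $(n-1)$-sphere and $n=m+1-t$.

The functional $g\mapsto\deg(x_\rho gu)$ kills the multiples of $\Theta$ and all monomials supported outside $\varGamma$. It does not kill $x_{\sigma\setminus\rho}$. So $K[\varGamma]/(\Theta)$ is nonzero in degree $d-k-t$. However,
\[
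t+n=m+1<d\qquad\text{and}\qquad 2(d-k-t)\ge d-t>n .
\]
This contradicts Lemma~\ref{lem:spare}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{mthm:main}}]
Let $U$ be as in Lemma~\ref{lem:euler}, and let $u$ lie in the radical of $Q_f|_U$. Let $v$ be a regular vertex. Then $\deg(f_{[v]}u^2)=0$. The support of each monomial of $f_{[v]}$ contains $v$ and so is regular. One of these monomials is $x_v^{d-2k}$. Theorem~\ref{mthm:hall} therefore gives $x_vu=0$.

By Proposition~\ref{prp:descent} with $t=1$, the linear map $u\mapsto(\deg(x_\sigma u))_\sigma$ is injective on the radical, where $\sigma$ runs over the floating faces with $d-k$ vertices. This is the asserted bound, and for full $M$ it gives (2). For $U=\BR^k$, the radical is the kernel of $f$. Since $\dim\BR^k=\dim\BR^{d-k}$, we also obtain (1).
\end{proof}

The proof locates the defect exactly.

\begin{cor}\label{cor:local}
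Let $M$ be any rational homology sphere, let $X$ be the subcomplex induced on its singular vertices, and let $k$ and $f$ be as in Theorem~\ref{mthm:main}. Then the cokernel of $f\colon\AR^k(M)\to\AR^{d-k}(M)$ is the degree $d-k$ part of $K[X]/(\Theta,f)$.
\end{cor}

\begin{proof}
We have seen that $x_v$ annihilates the kernel of $f$ for each regular vertex $v$. By duality, the image of $f$ contains $x_v\AR^{d-k-1}(M)$. These $x_v$ generate the kernel of $K[M]\to K[X]$.
\end{proof}

\section{Beyond full triangulations, and face numbers}\label{sec:faces}

Injectivity of a single linear form needs less than fullness. Let $\ell=\sum_vx_v$.

\begin{thm}\label{thm:weak}
Let $1\le t\le d-2k$. The kernel of $\ell\colon\BR^k\to\BR^{k+1}$ has dimension at most the number of $t$-floating faces with $d-k$ vertices.
\end{thm}

\begin{proof}
Let $\ell u=0$, let $\rho$ be a regular face with $t$ vertices, and let $v\in\rho$. Put $s=d-2k-t$ and $f=\ell^{s+1}x_{\rho\setminus v}$. Then $fu=0$, so Lemma~\ref{lem:euler} with $U=\BR^k$ gives $\deg(f_{[v]}u^2)=0$. Here $f_{[v]}=(s+1)\ell^sx_\rho$. All its monomials have regular support, and one of them is $x_v^sx_\rho$. Theorem~\ref{mthm:hall} gives $x_\rho u=0$, and the bound follows from Proposition~\ref{prp:descent}.
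\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{mcor:g}}]
(1) Let $k+1\le d/2$. Then $d-2k\ge2$ and $d-k\ge d/2+1$, so no face with $d-k$ vertices is $2$-floating. By Theorem~\ref{thm:weak}, $\ell$ is injective on $\AR^k(\varSigma)$. Following Stanley \cite{StanleyHL}, we conclude that
\[
g_j=h_j-h_{j-1}=\dim\big(\AR(\varSigma)/(\ell)\big)^j\qquad\text{for } j\le d/2 .
\]
So $g$ is an $M$-vector. The $h$-vector is symmetric by (G), and Billera and Lee \cite{BL} provide a simplicial polytope with this $h$-vector.

If $\varSigma$ is full, then every face has a vertex of the same level, and any edge of the face through that vertex will do. If all nonempty singular faces are vertices, then all faces of positive dimension have level $d-1$.

(2) Deleting a vertex $v$ from $\varDelta$ leaves a Cohen--Macaulay complex of the same dimension, so $\widetilde H_{d-1}(\varDelta)\to\widetilde H_{d-2}(\lk v)$ is onto. Links are again doubly Cohen--Macaulay. By induction, every facet lies in the support of a rational cycle. Hence $\widetilde H_{d-1}(\varDelta;\Q)$ has a basis $\mu_1,\dots,\mu_b$ of cycles with support $\varDelta$.

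The corresponding degree maps are linearly independent, and $b=h_d=\dim\AR^d(\varDelta)$. The socle of $\AR(\varDelta)$ lies in degree $d$ \cite[Section III.3]{Stanley96}. So $\AR(\varDelta)$ embeds in $\bigoplus_i\BR(\mu_i)$. By Theorem~\ref{mthm:main}, $\ell^{d-2k}$ is injective on $\AR^k(\varDelta)$ for $k<d/2$. This gives $h_k\le h_{d-k}$, and the claim on the $g$-vector follows as in (1).
\end{proof}

\end{document}
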